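\documentclass[a4paper,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\Nu}{\mathrm{Nu}}
\newcommand{\Ra}{\mathrm{Ra}}
\renewcommand{\Pr}{\mathrm{Pr}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\fa}{\mathfrak{a}}

\title{Ultimate Heat Transport in Rayleigh-B\'enard Convection\\ With Navier-Slip Boundary Conditions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

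\begin{abstract}
The Nusselt number in Rayleigh-B\'enard convection is at most of order $\Ra^{1/2}$, but the flows known to saturate this bound do not solve the momentum equation. In this paper the exponent $\frac12$ is shown to be sharp for the Boussinesq equations themselves, provided that the walls may be rough. We consider a three-dimensional cell with isothermal horizontal plates and insulated sides. Its walls are impermeable and either stress-free or of Navier type with a small constant slip coefficient. For every $\varepsilon>0$ and every large $\Ra$ we construct corrugations of the wall, arbitrarily small in $C^1$, for which there is a steady solution with $\Nu\ge\Ra^{1/2-\varepsilon}$ whenever the Prandtl number is sufficiently large or infinite. The bound $\Nu\le C\Ra^{1/2}$ holds uniformly in the same class of walls.
\end{abstract}

\section{Introduction}

\subsection{Motivation}

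A fluid that is heated from below carries far more heat than it would at rest. In oceans and stars the forcing is beyond the reach of experiments, so that predictions rest on a scaling law, and two such laws have been competing for sixty years. An upper bound can exclude a law. To show that a law occurs, and hence that a bound cannot be improved, one has to exhibit solutions. Here this is done for the larger of the two exponents, in a cell with rough walls along which the fluid can slip.

\subsection{Rayleigh-B\'enard Convection}

In non-dimensional form the velocity $u$, the pressure $p$ and the temperature $\theta$ solve
\begin{equation}\label{boussinesq}
\begin{aligned}
\Pr^{-1}(u_t+u\cdot\nabla u)+\nabla p-\Delta u&=\Ra\,\theta e_3,\qquad \nabla\cdot u=0,\\
\theta_t+u\cdot\nabla\theta-\Delta\theta&=0,
\end{aligned}
\end{equation}
where $\Ra$ is the Rayleigh number and $\Pr\in(0,\infty]$ is the Prandtl number. The temperature is $1$ on the lower plate and $0$ on the upper one, and the Nusselt number $\Nu$ measures the heat flux between them. On the walls we impose the Navier-slip conditions
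\begin{equation}\label{navier}
u\cdot n=0,\qquad (\D u\,n+\alpha u)_{\mathrm{tan}}=0,
\end{equation}
with the symmetric gradient $\D u$ and a constant $\alpha\ge0$. For $\alpha=0$ the walls are stress-free.

The classical law $\Nu\sim\Ra^{1/3}$ goes back to Malkus (1954), and the ultimate exponent $\frac12$ to Kraichnan (1962) and Spiegel (1963). For no-slip walls the bound $\Nu\lesssim\Ra^{1/2}$ is due to Howard (1963) and Doering and Constantin (1996). Goluskin and Doering (2016) extended it to rough walls, with a constant that depends only on the mean square slope. For two-dimensional flows between curved Navier-slip walls it is proven in Bleitner (2024), which is the starting point of this paper.

Smaller exponents are available for regular walls. Between flat no-slip plates the classical bound holds up to a logarithm if $\Pr$ is large (Choffrut, Nobili and Otto 2016). Between flat stress-free plates Whitehead and Doering (2011, 2012) obtained $\Ra^{5/12}$ in two dimensions, and in three dimensions for $\Pr=\infty$. Ding, Jin, Li and Wen (2026) recently lowered both exponents to $\frac25$. For Navier-slip walls in two dimensions, Bleitner and Nobili (2024) and Bleitner (2024), following Drivas, Nguyen and Nobili (2022), showed $\Nu\lesssim\Ra^{5/12}+\Pr^{-1/6}\Ra^{1/2}$, with constants that depend on the slip coefficient and the curvature.

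Much less is known about attaining the exponent $\frac12$. Doering and Tobasco (2019) and Kumar (2024) constructed branching flows that saturate the bound, the former up to a logarithm. These flows obey the energy balance but not the momentum equation, and Doering and Tobasco ask whether buoyancy can realize such transport. Exponents near $\frac12$ have been observed over rough walls in finite ranges of $\Ra$ (Roche et al.\ 2001; Toppaladoddi, Succi and Wettlaufer 2017), but may be transient (Zhu et al.\ 2017). The asymptotics of steady rolls give $\frac13$ (Chini and Cox 2009). We are not aware of any proof that solutions of \eqref{boussinesq} between impermeable isothermal walls can have an exponent above $\frac13$.

We fix a cell and a small $\alpha\ge0$, and prove that for every $\varepsilon>0$ and all large $\Ra$
\[
\Ra^{\frac12-\varepsilon}\le\sup\Nu\le C\,\Ra^{\frac12}.
\]
The supremum is taken over steady solutions, Prandtl numbers, and walls in an arbitrarily small $C^1$-neighborhood of the given one. The lower bound holds in particular for $\Pr=\infty$. The exact statements are Theorems \ref{thm_upper} and \ref{thm_main}.

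The mechanism is as follows. A single roll moves along the wall with speed $U$. If a layer of thickness $P$ takes on the temperature of each plate that it passes, then $\Nu\approx PU$. The buoyancy of the layer sustains the speed $U\approx\Ra P$, so $\Nu\approx\Ra P^2$. Diffusion alone gives $P\approx U^{-1/2}$, which is the classical law. Fine grooves, however, force the fluid at the wall to follow them, and meandering grooves therefore drive small cells transverse to the roll. A nested sequence of such cells brings all of a much thicker layer close to the plate. The roll can supply the required power for $P$ almost as large as $\Ra^{-1/4}$.

Several ingredients have predecessors. The effect of fine grooves on slip was identified by Bucur, Feireisl and Ne\v{c}asov\'a (2008), and their critical size by Casado-D\'iaz, Luna-Laynez and Su\'arez-Grau (2010). Oblique grooves are used to stir microchannels (Stroock et al.\ 2002), and a hierarchy of scales near the wall appears in Busse (1969) and in the branching flows. That a thin plume acts as a stress proportional to its heat flux divided by its speed is familiar from the formal theories of Roberts (1979) and Jimenez and Zufiria (1987).

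\subsection{Structure of the Paper}

Section \ref{sec_slip} collects facts about Stokes flows with slip. The main results are stated in Section \ref{sec_results}. The wall is designed in Section \ref{sec_pattern}, the flow over it is estimated in Section \ref{sec_apriori}, and the theorems are proven in Section \ref{sec_proofs}.

\subsection{Notation}\label{sec_notation}

\begin{description}
\item[$D$, $\Gamma^\pm$.] $D=-D$ is a fixed smooth, bounded, convex domain of height $1$ in the $(x_1,x_3)$-plane. Its boundary contains a horizontal segment $\Gamma^-$ at the bottom, and $\Gamma^+=-\Gamma^-$. A rectangle with slightly rounded corners is an example.

\item[$\Omega$, $y$.] The smooth cell is $\Omega=D\times\T$, where $y=x_2\in\T=\mathbb{R}/2\pi\mathbb{Z}$. Integrals in $y$ are normalized so that $\T$ has measure one.

\item[$s$, $r$, $\tau$.] $s\in\mathbb{R}/2S\mathbb{Z}$ is the counterclockwise arc length on $\partial D$, measured from the midpoint of $\Gamma^-$. The unit tangent is $\tau$, the curvature is $\kappa\ge0$, and $r$ is the signed distance to $\partial D$, positive inside. Near the wall, $u_s=u\cdot\tau$, $u_r=u\cdot\nabla r$ and $u_y=u_2$.

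\item[$\Omega_h$.] For smooth $h=h(s,y)\ge0$ with $\|h\|_{C^1}\le h_0$ the rough cell is $\Omega_h=\Omega\cup\{-h<r\le0\}$. Here $h_0=h_0(D)$ is small. The plates $\Gamma_h^\pm$ are the parts of $\partial\Omega_h$ with $s\in\Gamma^\pm$.

\item[$\bar f$, $f'$, $u^\flat$.] For fields on $\Omega$, $\bar f$ is the average in $y$ and $f'=f-\bar f$. The planar part of $u$ is $u^\flat=(u_1,0,u_3)$.

\item[$\iota$.] The rotation $\iota(x_1,y,x_3)=(-x_1,y,-x_3)$ acts as $s\mapsto s+S$. A function is odd if $f\circ\iota=-f$.

\item[$\varsigma$.] A fixed smooth function with values in $[0,1]$, equal to $1$ on $(-\infty,-1]$ and to $0$ on $[0,\infty)$.

\item[$\lesssim$.] Implicit constants may depend on $D$, $\alpha$ and fixed exponents, but not on $\Ra$, $\Pr$ or $h$.
\end{description}

The domains $\Omega_h$ are images of $\Omega$ under diffeomorphisms that change only $r$ and are $O(\|h\|_{C^1})$-close to the identity in $C^1$. Their Sobolev, trace and Korn constants are therefore uniform, and so is the constant for solving $\nabla\cdot v=f$ in $H^1_0$.

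\section{Navier-Slip and Grooved Domains}\label{sec_slip}

The natural space and bilinear form for \eqref{navier} are
\[
\cV_h=\{u\in H^1(\Omega_h):\nabla\cdot u=0,\ u\cdot n=0\},\qquad
\fa_h(u,v)=2\int_{\Omega_h}\D u:\D v+2\alpha\int_{\partial\Omega_h}u\cdot v.
\]
We write $\fa=\fa_0$.

\subsection{Coercivity and Fine Grooves}

\begin{lemma}[Coercivity]\label{lem_korn}
If $h_0$ is small, then $\|\nabla u\|_2+\|u^\flat\|_2\lesssim\|\D u\|_2$ for all $u\in\cV_h$.
\end{lemma}

\begin{proof}
By Korn's inequality $\|u-\varrho-ce_2\|_{H^1}\lesssim\|\D u\|_2$ for a planar rigid motion $\varrho$ and a constant $c$. Since $\nabla(r+h)$ is normal to the wall, $\varrho\cdot\nabla(r+h)+c\,\partial_yh$ is $O(\|\D u\|_2)$ in $L^2(ds\,dy)$. Averaging in $y$ removes the second term and gives $\|\varrho\cdot n\|_{L^2(\partial D)}\lesssim\|\D u\|_2+h_0|\varrho|$. As $D$ is not a disk, the left-hand side is a norm on planar rigid motions. Hence $|\varrho|\lesssim\|\D u\|_2$.
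\end{proof}

Let $\beta$ and $Y-y$ be smooth functions on $\partial\Omega$ with
\begin{equation}\label{first_integral}
\partial_yY>0,\qquad \partial_sY+\beta\,\partial_yY=0.
\end{equation}
For large integers $j$ we cut grooves along the level lines of $Y$ by setting
\begin{equation}\label{grooves}
h_j=j^{-3/2}\log j\,(1+\sin jY).
\end{equation}
Then $h_j\to0$ in $C^{1,\nu}$ for every $\nu<\frac12$. Nevertheless the limit space is
\[
\cV^\beta=\{u\in\cV_0: u_y=\beta u_s\text{ on }\partial\Omega\}.
\]
This is the effect found by Bucur, Feireisl and Ne\v{c}asov\'a (2008) and Casado-D\'iaz, Luna-Laynez and Su\'arez-Grau (2010). We include a proof for curved grooves.

\begin{lemma}[Fine Grooves]\label{lem_grooves}
\leavevmode
\begin{enumerate}
\item[(a)] If $u_j\in\cV_{h_j}$ and $\|\D u_j\|_2$ is bounded, then $\|u_j\|_{H^1}$ is bounded, and all weak limit points of $u_j|_\Omega$ lie in $\cV^\beta$.
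\item[(b)] For $v\in\cV^\beta$ there are $v_j\in\cV_{h_j}$ with $\|v_j-v\|_{H^1(\Omega)}+\|v_j\|_{H^1(\Omega_{h_j}\setminus\Omega)}\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Assume first that $u_j$ is bounded in $H^1$, with weak limit $u$. At $r=-h_j$ one has
\[
(u_j)_r=-j^{-1/2}\log j\,\cos(jY)\,u_j\cdot\nabla Y.
\]
The traces of $u_j$ at $r=-h_j$ and $r=0$ differ by $O(j^{-3/4}\log j)$ in $L^2$, and the latter converge strongly in $L^2$. Thus $u_r=0$ on $\partial\Omega$. For smooth $\phi$, an integration by parts in $y$ and interpolation give $\|\phi\cos jY\|_{H^{-1/2}(\partial\Omega)}=O(j^{-1/2})$. Multiply the boundary condition by $j^{1/2}\phi\cos(jY)/\log j$ and integrate. The left-hand side tends to zero and the right-hand side to $-\frac12\int_{\partial\Omega}\phi\,u\cdot\nabla Y$. By \eqref{first_integral} this shows $u_y=\beta u_s$.

If $\|u_j\|_{H^1}\to\infty$ along a subsequence, then by Lemma \ref{lem_korn} the normalized fields accumulate at a nonzero multiple of $e_2$. This field is not in $\cV^\beta$, a contradiction.

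(b) Since $v\cdot\nabla r$ and $v\cdot\nabla Y$ have zero trace, $v$ is an $H^1$-limit of fields $\tilde v$, smooth near $\overline\Omega$, for which these two components vanish on $\partial\Omega$. For such a field
\[
m_j(s,y):=\tilde v\cdot\nabla(r+h_j)\big|_{r=-h_j}=h_j\big(f_1+j^{-1/2}\log j\,\cos(jY)f_2\big)
\]
with $f_1,f_2$ bounded in $C^1$. Hence $m_j\to0$ in $C^1$. Subtracting $m_j\nabla r$, cut off away from the wall, makes $\tilde v$ tangent to $\partial\Omega_{h_j}$. The divergence is then removed by a field in $H^1_0(\Omega_{h_j})$ of norm $\lesssim\|\nabla\cdot\tilde v\|_{L^2(\Omega)}+o(1)$. A diagonal argument concludes the proof.
\end{proof}

\subsection{Elliptic Estimates}

Write $\Sigma u=2\D u\,n+2\alpha u$ and consider
\begin{equation}\label{stokes}
-\Delta u+\nabla p=f,\quad\nabla\cdot u=0\ \text{ in }\Omega,\qquad
u_r=0,\quad u_y=g,\quad(\Sigma u)_s=k\ \text{ on }\partial\Omega.
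\end{equation}
By Lemma \ref{lem_korn} there is a unique weak solution, which we denote by $u=\cS f+\cG g+\cK k$. These operators commute with translations in $y$. For data independent of $y$, the problem splits into a planar Navier-slip problem and a Dirichlet problem for $u_y$. In particular, $(\cG g)^\flat$ always has zero average in $y$.

The boundary conditions are complementing. Indeed, integration by parts shows that a decaying Fourier mode solving the homogeneous half-space problem has $\D u=0$. The theory of Agmon, Douglis and Nirenberg (1964) therefore applies. For $1<q<\infty$ it gives $W^{2,q}$-regularity of solutions and, for all $u,p$ with $u_r=0$ on $\partial\Omega$,
\begin{equation}\label{adn}
\begin{aligned}
\|u\|_{W^{2,q}}+\|p\|_{W^{1,q}}\lesssim{}&\|\Delta u-\nabla p\|_q+\|\nabla\cdot u\|_{W^{1,q}}+\|u\|_q+\|p\|_q\\
&+\|u_y\|_{W^{2-1/q,q}(\partial\Omega)}+\|(\Sigma u)_s\|_{W^{1-1/q,q}(\partial\Omega)}.
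\end{aligned}
\end{equation}
By uniqueness, the solution of \eqref{stokes} satisfies
\begin{equation}\label{w2q}
\|u\|_{W^{2,q}}\lesssim\|f\|_q+\|g\|_{W^{2-1/q,q}}+\|k\|_{W^{1-1/q,q}}.
\end{equation}

\begin{lemma}[Rough Data]\label{lem_rough}
For $1<q<\infty$ one has $\|\cG g\|_q\lesssim\|g\|_{L^q(\partial\Omega)}$ and $\|\cK k\|_{W^{1,q}}\lesssim\|k\|_{L^q(\partial\Omega)}$.
\end{lemma}

\begin{proof}
For $v=\cS f$, Green's formula reads $\int_\Omega(\cG g+\cK k)\cdot f=\int_{\partial\Omega}(kv_s-g(\Sigma v)_y)$. By \eqref{w2q} with the dual exponent, $\cG$ maps $L^q(\partial\Omega)$ to $L^q$, and $\cK$ maps $W^{-1,q}(\partial\Omega)$ to $L^q$. As $\cK$ also maps $W^{1,q}(\partial\Omega)$ to $W^{2,q}$, complex interpolation gives the second bound.
\end{proof}

\begin{lemma}[Fluctuations]\label{lem_weight}
For $1<q<\infty$ there is $c>0$ such that the following holds for small $P$ with $1/P\in\mathbb{N}$. Let $f,g,k$ be $2\pi P$-periodic in $y$ with zero average. Let $\phi(x_1,x_3)$ be $1$-Lipschitz, let $\phi_P$ be its mollification at scale $P$, and put $\rho=e^{c\phi_P/P}$. Then the solution of \eqref{stokes} satisfies
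\[
\sum_{i=0}^2P^{i-2}\|\rho\nabla^iu\|_q\lesssim\|\rho f\|_q+\|\rho g\|_{W^{2-1/q,q}}+\|\rho k\|_{W^{1-1/q,q}}.
\]
\end{lemma}

\begin{proof}
Both $u$ and, after normalization, $p$ are $2\pi P$-periodic with zero average. By Poincar\'e's inequality in $y$,
\[
P^{-2}\|\rho u\|_q+P^{-1}\|\rho\nabla u\|_q+P^{-1}\|\rho p\|_q\lesssim Z:=\|\rho\nabla^2u\|_q+\|\rho\nabla p\|_q.
\]
Apply \eqref{adn} to $(\rho u,\rho p)$. Since $|\nabla^i\rho|\lesssim cP^{-i}\rho$ for $i=1,2$, the commutators and the lower order terms are $\lesssim(c+P)Z$. For the commutator on the boundary this follows from the trace theorem. These terms are absorbed if $c$ and $P$ are small.
\end{proof}

\subsection{Wall Stress and Wall Velocity}

A wall stress of one sign moves the fluid along the entire wall. The proof is related to positivity results for the biharmonic Steklov problem (Gazzola and Sweers 2008).

\begin{lemma}[Positivity]\label{lem_positive}
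There are $\alpha_0,c_0>0$, depending only on $D$, such that for $0\le\alpha\le\alpha_0$ and $0\le k\in L^4(\partial D)$ one has $(\cK k)_s\ge c_0\|k\|_{L^1(\partial D)}$ on $\partial D$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem_rough} we may assume that $k$ is smooth. Let $\cH$ be the harmonic extension from $\partial D$ to $D$. A planar, divergence-free, tangent field $v$ with vorticity $\omega$ satisfies $v_s=\cH^*\omega$ by Green's formula. It also satisfies the standard identities
\[
2\tau\cdot\D v\,n=\omega-2\kappa v_s,\qquad 2\|\D v\|_2^2=\|\omega\|_2^2-2\int_{\partial D}\kappa v_s^2,
\]
see Bleitner (2024, Section 2.1), where $\kappa$ has the opposite sign. The kernel of $\cH^*\cH$ is bounded below by a positive constant, because the Poisson kernel is so on any fixed interior disk.

Let $\alpha=0$ and $v=\cK k$. Then $\omega$ is harmonic, so $v_s=\cH^*\cH(2\kappa v_s+k)$. The negative part of $v_s$ therefore obeys $v_s^-\le\cH^*\cH(2\kappa v_s^-)=\tilde v_s$, where $\tilde v$ is the field with vorticity $\tilde\omega=\cH(2\kappa v_s^-)$. It follows that
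\[
\|\tilde\omega\|_2^2=\int_{\partial D}2\kappa v_s^-\tilde v_s\le\int_{\partial D}2\kappa\tilde v_s^2.
\]
Hence $\D\tilde v=0$, and $\tilde v=0$ by Lemma \ref{lem_korn}. So $v_s\ge0$, and then $v_s\ge\cH^*\cH k\ge2c_0\|k\|_1$.

For $\alpha=0$ the operator $\cN k=(\cK k)_s$ is symmetric and nonnegative on $L^2(\partial D)$. It maps $H^{-1/2}$ to $H^{1/2}$ and $H^{1/2}$ to $H^{3/2}$. Hence it maps $L^2$ to $H^1\subset L^\infty$, and by duality $L^1$ to $L^2$. For $\alpha>0$ the wall velocity is $\cN k-2\alpha\cN(1+2\alpha\cN)^{-1}\cN k$, and the second term is bounded by $C\alpha\|k\|_1$.
\end{proof}

\section{Rayleigh-B\'enard Convection}

\subsection{The Model}

We study steady solutions of \eqref{boussinesq}, \eqref{navier} in $\Omega_h$, with $\theta=1$ on $\Gamma_h^-$, $\theta=0$ on $\Gamma_h^+$ and $n\cdot\nabla\theta=0$ on the rest of the wall. Put $\vartheta=\theta-\frac12$. A steady solution is a pair $u\in\cV_h$, $\theta\in H^1(\Omega_h)$, with these values on the plates, such that
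\begin{align}
\fa_h(u,v)+\Pr^{-1}\int_{\Omega_h}(u\cdot\nabla u)\cdot v&=\Ra\int_{\Omega_h}\vartheta v_3,\label{momentum}\\
\int_{\Omega_h}(\nabla\theta-\vartheta u)\cdot\nabla g&=0\label{heat}
\end{align}
for all $v\in\cV_h$ and all $g\in H^1$ that vanish on the plates. For each $u\in\cV_h$ the problem \eqref{heat} has a unique solution, and $0\le\theta\le1$ by the maximum principle.

\begin{definition}[Nusselt Number]
We set $\Nu=\int_{\Omega_h}|\nabla\theta|^2$.
\end{definition}

By \eqref{flux} below, this is the heat flux through either plate per unit length in $y$. Dividing it by the conductive flux would change it by a factor of order one, uniformly in $h$.

\subsection{Main Results}\label{sec_results}

The bound with exponent $\frac12$ does not depend on the curvature of the wall.

\begin{theorem}\label{thm_upper}
There is $C=C(D)$ such that for $\Ra\ge1$, $\alpha\ge0$, $0<\Pr\le\infty$ and $\|h\|_{C^1}\le h_0$ every steady solution in $\Omega_h$ satisfies $\Nu\le C\,\Ra^{1/2}$.
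\end{theorem}

This is an adaptation of the direct method of Seis (2015) and Bleitner (2024). The main result is that the exponent cannot be lowered.

\begin{theorem}[Main Result]\label{thm_main}
Let $D$ be as in Section \ref{sec_notation}, let $0\le\alpha\le\alpha_0(D)$ and $\varepsilon>0$. For every $\Ra\ge\Ra_0(D,\alpha,\varepsilon)$ there are $\Pr_0<\infty$ and smooth functions $h_j\ge0$ with
\[
\|h_j\|_{C^{1,\nu}}\to0\quad\text{as }j\to\infty,\qquad\text{for all }\nu<\tfrac12,
\]
such that for every $j$ and every $\Pr\in[\Pr_0,\infty]$ there is a steady solution in $\Omega_{h_j}$ with
\[
\Nu\ge\Ra^{\frac12-\varepsilon}.
\]
\end{theorem}

Both theorems are proven in Section \ref{sec_proofs}.

The walls in Theorem \ref{thm_main} are at rest, and the flow is driven by buoyancy alone. The area of the plates and their distance are arbitrarily close to those of the smooth cell. Even without inertia, the exponent exceeds the value $\frac25$ that limits convection between flat stress-free plates. Consequently, for these cells, any bound with an exponent below $\frac12$ at large $\Pr$ must use more regularity of the wall than $C^{1,\nu}$ with $\nu<\frac12$.

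The result has the following limitations. The corrugation depends on $\Ra$, and so do $\Pr_0$ and the width of the grooves, which come from a compactness argument. Nothing is claimed about stability. Whether an exponent above $\frac13$ occurs for flat plates, for no-slip walls, or at a fixed finite $\Pr$ is not decided here.

\subsection{Nusselt Number Representations}

\begin{lemma}\label{lem_nusselt}
Let $u\in\cV_h$ and let $\theta$ solve \eqref{heat}. If $g\in H^1$ takes constant values $g^\pm$ on $\Gamma_h^\pm$, then
\begin{equation}\label{flux}
\int(\nabla\theta-\vartheta u)\cdot\nabla g=\Nu\,(g^--g^+).
\end{equation}
If $\xi$ is Lipschitz and $F\in C^{1,1}([0,1])$ satisfies $F'(0)=F'(1)=0$, then
\begin{equation}\label{renormalized}
\Big|\int F(\theta)\,u\cdot\nabla\xi\Big|\le\int|\xi||F''(\theta)||\nabla\theta|^2+\int|F'(\theta)||\nabla\theta||\nabla\xi|.
\end{equation}
Moreover $\int\theta u_3\lesssim1+\Nu$ and $\Nu\lesssim1+\|u\|_1$.
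\end{lemma}

\begin{proof}
Test \eqref{heat} with $g-g^+-(g^--g^+)\theta$ for \eqref{flux}, and with $F'(\theta)\xi$ for \eqref{renormalized}. Next let $F(0)=0$ and $F'(\theta)=\min\{1,\theta/\eta,(1-\theta)/\eta\}$. Then \eqref{flux} with $g=\int_0^\theta|F''|$ gives $\int|F''(\theta)||\nabla\theta|^2=2\Nu$. Taking $\xi=x_3$ in \eqref{renormalized} and letting $\eta\to0$ bounds $\int\theta u_3$. The last estimate follows from \eqref{flux} with a fixed smooth $g$.
\end{proof}

\subsection{The Groove Pattern}\label{sec_pattern}

Fix $0<\gamma\le\frac1{100}$ with $3\gamma\le\varepsilon$, and let $\mu=\gamma^2/300$. From now on $\Ra$ is large in terms of the fixed parameters. Set
\begin{gather*}
P=\lceil\Ra^{1/4+\gamma}\rceil^{-1},\qquad U_*=\Ra P,\qquad M=\lceil\Ra^\mu\rceil,\qquad\Lambda=(\log\Ra)^2,\\
\ell=M^{-42/\gamma},\qquad B=M^{16}P/\ell,\qquad\delta=PM^{-K},\qquad\lambda_l=\delta M^l\quad(0\le l\le K),
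\end{gather*}
where $K$ is the least integer with $BU_*\delta\le1$. The grooves will meander on two strips of length $\ell$, with angles of at most $B$, on the transverse scales $\lambda_l$. These scales range from $\lambda_0=\delta$ to $\lambda_K=P$, and their reciprocals are integers.

Since $B/P\le\Ra^{\gamma/6}$, $\Ra P^3\ge\Ra^{0.21}$, $\Ra P^4\le\Ra^{-4\gamma}$ and $\delta^{-1}\le MBU_*\le\Ra$, we have
\begin{equation}\label{parameters}
2\le K\le\frac1\mu,\qquad\frac{M^2B^2}{\delta}\le\Ra^{-3\gamma},\qquad MB+\frac\delta P+\frac PB\le M^{-21},\qquad\Lambda P\le\ell.
\end{equation}
Every fixed power of $\Lambda$ is $o(M)$, and $e^{-c\Lambda}$ is smaller than every power of $\Ra$.

The basic flow on $\T\times[0,\infty)$ is
\[
w(y,z)=\big(\varphi'(z)\sin y,\,-\varphi(z)\cos y\big),\qquad\varphi(z)=ze^{-z}\varsigma(z-\Lambda).
\]
For $z\le\Lambda-1$ it is the Stokes flow with wall velocity $\sin y$ and pressure $-2e^{-z}\cos y$. Let $\Phi^t$ be its flow map. Define $T$, $Q$ and $H$ by
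\[
T=\log(M\Lambda),\qquad Q(z)=\int_1^z\frac{e^t}{t}\,dt,\qquad Q(H)=\log\Lambda-3.
\]
Then $H\to\infty$ as $\Ra\to\infty$, and $H\le\Lambda-2$.

\begin{lemma}[Cell Flow]\label{lem_cell}
\leavevmode
\begin{enumerate}
\item[(a)] $\Phi^t$ is $e^{|t|}$-Lipschitz, and it is the identity on $\{z\ge\Lambda\}$.
\item[(b)] If $|y|\le e^{-T}$ and $z\le H$, then $\Phi^T(y,z)$ has height at most $1/M$.
\item[(c)] If $z\ge H+1$ and $0\le t\le T$, then $\Phi^t(y,z)$ has height greater than $\Lambda/M$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) For $z\le\Lambda-1$ the eigenvalues of $\D w$ are $\pm(1-z)e^{-z}$, and for larger $z$ they are $O(\Lambda e^{-\Lambda})$. So they lie in $[-1,1]$.

(b) Since $|\varphi'|\le1$, one has $|y(t)|\le e^{t-T}$ for $t\le T$. Thus the height decreases and $\int_0^T\cos y\,dt\ge T-1$. As $\frac{d}{dt}Q(z)=-\cos y$, we get $Q(z(T))\le-\log M-2$. Now use $Q(z)\ge\log z-2$.

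(c) Since $Q(H+1)/Q(H)\to e$, we have $Q(H+1)>2\log\Lambda$. From $\frac{d}{dt}Q(z)\ge-1$ it follows that $Q(z(t))>\log(\Lambda/M)\ge Q(\Lambda/M)$.
\end{proof}

We now define a field $W(s,y,z)$ in the $(y,z)$-plane, with $s$ playing the role of time. Let $m=\lceil\pi e^T\rceil\le4M\Lambda$, and fix $a_0\in C_c^\infty(0,2)$ with $0\le a_0\le1$ and $\int a_0=1$. For $1\le l\le K$ and $1\le i\le m$, a \emph{pulse} $(l,i,\pm)$ is an interval $[s_0,s_0+2T\lambda_l/B]$ on which
\[
W=\pm a(s)\,w\Big(\frac y{\lambda_l}-\frac{2\pi i}m,\frac z{\lambda_l}\Big),\qquad a(s)=B\,a_0\Big(\frac{B(s-s_0)}{T\lambda_l}\Big).
\]
The flow of $W$ across a pulse is a shifted and rescaled copy of $\Phi^{\pm T}$.

A \emph{block} $I$ of level $l$ begins with an interval $I^\circ$ of length $\delta/B$ on which $W=0$. For $l=0$ this is the whole block. For $l\ge1$ it continues, for $i=1,\dots,m$ in turn, with
\[
\text{a pulse }(l,i,+),\qquad\text{a block }I_i\text{ of level }l-1,\qquad\text{a pulse }(l,i,-).
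\]
By induction, the flow across any block is the identity. The lengths of the blocks satisfy $L_l=\delta/B+m(4T\lambda_l/B+L_{l-1})$, which gives $L_K\lesssim M\Lambda^{K+1}P/B$. Hence $L_K\le M^{-14}\ell$. We place $M^{14}$ blocks of level $K$ in $[0,\ell]$ and set $W=0$ on the rest of this interval.

On $\partial\Omega$ define
\[
\beta(s,y)=\beta(s+S,y)=W_y(s,y,0)\quad\text{for }0\le s\le\ell,
\]
and let $\beta=0$ outside these two \emph{strips}, which lie in the flat plates. Then $|\nabla^i\beta|\lesssim B\delta^{-i}$ for $i\le2$. Let $Y(s,\cdot)$ be the inverse of the flow of $dy/ds=\beta$ from $0$ to $s$. This flow is the identity across each strip. So $Y-y$ is a smooth function on $\partial\Omega$, invariant under $\iota$ and $2\pi P$-periodic, and \eqref{first_integral} holds.

Call a function $\xi(s,y,z)$ with values in $[0,1]$ \emph{transported} if $\partial_s\xi+W\cdot\nabla_{y,z}\xi=0$ and $\xi=0$ for $z\ge\Lambda P$. Let $\chi_0(z)=\varsigma(z/P-H-2)$, which equals $1$ for $z\le(H+1)P$ and $0$ for $z\ge(H+2)P$.

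\begin{lemma}[Transported Functions]\label{lem_transported}
\leavevmode
\begin{enumerate}
\item[(a)] On a block $I$ of level $l\ge1$ there are transported functions $\xi_1,\dots,\xi_m$ with
\[
\sum_i\xi_i\ge\mathbf{1}_{z\le H\lambda_l}\ \text{ on }I^\circ,\qquad
\xi_i\le\mathbf{1}_{z\le H\lambda_{l-1}}\ \text{ on }I_i^\circ,\qquad
|\nabla\xi_i|\lesssim\frac{M^3\Lambda^{K+2}}{z+\delta}.
\]
\item[(b)] The transported function $\chi$ on $[0,\ell]$ with initial value $\chi_0$ satisfies $|\nabla\chi|\lesssim M\Lambda/P$. It equals $\chi_0$ at $s=\ell$ and on $I^\circ$ for each block $I$ of level $K$.
\end{enumerate}
\end{lemma}

\begin{proof}
The flow from the beginning of a block of level $l$ to any of its points has the form $\Psi_1\circ\dots\circ\Psi_l$. Here $\Psi_k$ is a shifted copy at scale $\lambda_k$ of some $\Phi^t$ with $0\le t\le T$. By Lemma \ref{lem_cell}(a), $\Psi_k^{\pm1}$ is $M\Lambda$-Lipschitz and is the identity for $z\ge\Lambda\lambda_k$. Derivatives in $s$ are controlled by those in $(y,z)$ through the equation.

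(a) Let $\xi_i=\varsigma(z/\lambda_{l-1}-2)$ on $I_i^\circ$. On $I^\circ$ it is the composition of this function with the flow across the pulse $(l,i,+)$, so its Lipschitz constant there is $\lesssim M^2\Lambda/\lambda_l$. Every $y/\lambda_l$ lies within $e^{-T}$ of some $2\pi i/m$ modulo $2\pi$. The covering property thus follows from Lemma \ref{lem_cell}(b).

The function $\xi_i$ vanishes for $z\ge\Lambda\lambda_l$. At a lower point, let $k\ge1$ be minimal with $z\le\Lambda\lambda_k$. Then $\Psi_1^{-1},\dots,\Psi_{k-1}^{-1}$ are the identity near this point, and
\[
|\nabla\xi_i|\lesssim(M\Lambda)^{l-k+1}\frac{M^2\Lambda}{\lambda_l}\le\frac{M^3\Lambda^{K+1}}{\lambda_k}\lesssim\frac{M^3\Lambda^{K+2}}{z+\delta}.
\]

(b) By Lemma \ref{lem_cell}(c), $\chi_0\circ\Psi_K^{-1}=1$ for $z\le\Lambda\lambda_{K-1}$. The lower levels do not change this function, so it equals $\chi$.
\end{proof}

\subsection{A-Priori Estimates}\label{sec_apriori}

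In this section we work in the limit of infinitely fine grooves and infinite Prandtl number, with $\alpha\le\alpha_0$. To select a solution with a strong roll we add an artificial force, and then show that this force vanishes.

Call $(u,\theta)$ \emph{symmetric} if it is $2\pi P$-periodic in $y$, $u\circ\iota=\iota u$, and $\vartheta$ is odd. For planar fields write $\|\cdot\|$ for the norm of $W^{1,q_0}(D)$, where $\frac1{q_0}=\frac12-\frac\gamma4$. It controls the $C^{0,\gamma/2}$-norm. Fix a smooth, symmetric, planar field $R\in\cV_0$, independent of $y$, with $R_s=1$ on $\partial D$. For a constant $C_1\ge1$ and a temperature $\theta$ on $\Omega$, define
\begin{equation}\label{control}
\begin{gathered}
V=\cS(\Ra\,\bar\vartheta e_3),\qquad V_{\min}=\min_{\partial D}V_s,\\
U=\max\{U_*,\,V_{\min},\,\|V\|/C_1\},\qquad\sigma(\theta)=U-V_{\min}.
\end{gathered}
\end{equation}
The \emph{modified problem} consists of \eqref{heat} in $\Omega$ together with
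\begin{equation}\label{modified}
u\in\cV^\beta,\qquad\fa(u,v)=\Ra\int_\Omega\vartheta v_3+\sigma(\theta)\,\fa(R,v)\quad\text{for all }v\in\cV^\beta.
\end{equation}

\begin{proposition}\label{prop_apriori}
There is $C_1$ such that, for all large $\Ra$, every symmetric solution of the modified problem satisfies
\[
V_{\min}>\max\{U_*,\|V\|/C_1\}\qquad\text{and}\qquad\Nu\ge\Ra P^2.
\]
\end{proposition}

Fix such a solution. Implicit constants may depend on $C_1$, while constants called $C_0$ do not. By \eqref{w2q} and \eqref{control}, $U_*\le U\lesssim\Ra$, and $V^\sharp=V+\sigma R$ satisfies
\begin{equation}\label{sharp}
V^\sharp_s\ge U\ \text{ on }\partial D,\qquad\|V^\sharp\|\le C_0C_1U,\qquad\|V^\sharp\|_{W^{2,q}}\lesssim\Ra\quad(q<\infty).
\end{equation}
Let $A=\bar u^\flat$ be the planar mean flow, and let $U_0$ be the value of $A_s$ at $s=r=0$.

\begin{lemma}[Velocity Bound]\label{lem_velocity}
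\leavevmode
\begin{enumerate}
\item[(a)] $A_s\ge U/2$ on $\partial D$, and $\|A\|\le C_0C_1U$.
\item[(b)] One has $u'=b+b_1$, where $\|b\|_\infty\lesssim\Ra P^2$ and $\|b_1\|_\infty\lesssim MBU$, and where $|b_1|\lesssim\Ra^{-10}$ at distance at least $\Lambda P$ from the strips. If $G\subset D$ and $G_+$ is its $\Lambda P$-neighborhood in $D$, then
\[
\|b\|_{L^2(G\times\T)}\lesssim\Ra P^2\|\theta'\|_{L^2(G_+\times\T)}+\Ra^{-10}.
\]
\item[(c)] One has $\|u\|_\infty\lesssim U$. For $0\le s\le\ell$ and $r\le2\Lambda P$, with $W$ regarded as a field in the $(y,r)$-directions,
\[
|A-U_0\tau|+|u_s-U_0|\lesssim M^{-21}U,\qquad|u-A-U_0W(s,y,r)|\lesssim M^{-20}BU.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Let $q=3/\mu$, so that $\delta^{-3/q}\le M$, and let $b=\cS(\Ra\,\theta'e_3)$. In Lemma \ref{lem_weight} take $-\phi$ to be the distance to a point of $D$. The right-hand side is then $\lesssim\Ra P^{2/q}$. By periodicity and the Sobolev embedding at scale $P$,
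\[
\|b\|_\infty+P\|\nabla b\|_\infty\lesssim\Ra P^2.
\]
The same lemma with exponent $2$ and $\phi=-\operatorname{dist}(\cdot,G)$ gives the local bound in (b).

\emph{Decomposition.} We claim that $u=V^\sharp+b+d+e$, where
\begin{equation}\label{de}
d=\cG\big(\beta\,(V^\sharp+b+d+e)_s\big),\qquad e=-\cK\big(\beta\,(\Sigma(b+d+e))_y\big).
\end{equation}
To solve \eqref{de} we use the norms
\[
X_0(v)=\|v\|_\infty+\delta\|\nabla v\|_\infty+\delta^2\|\nabla^2v\|_q,\qquad X_1(v)=\|v\|_{W^{1,\infty}}+\delta\|\nabla^2v\|_q.
\]
They satisfy $X_0\lesssim X_1\lesssim X_0/\delta$. The Sobolev embedding at scale $\delta$ gives
\begin{equation}\label{sobolev}
X_0(v)\lesssim M\big(\|v\|_q+\delta^2\|\nabla^2v\|_q\big),\qquad X_1(v)\lesssim M\big(\|v\|_{W^{1,q}}+\delta\|\nabla^2v\|_q\big).
\end{equation}
Extend $\beta$ into $\Omega$ as $\tilde\beta=\beta\,\varsigma(r/\delta-1)$. Then \eqref{sobolev}, Lemma \ref{lem_rough}, \eqref{w2q} and the trace theorem yield
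\begin{align}
X_0(\cG(\beta f))&\lesssim MB\Big(\sup_{\operatorname{supp}\tilde\beta}|f|+\delta\|\nabla f\|_\infty+\delta^2\|\nabla^2f\|_q\Big),\label{G_bound}\\
X_1\big(\cK(\beta(\Sigma v)_y)\big)&\lesssim MB\,X_1(v).\notag
\end{align}
Equip pairs $(d,e)$ with the norm $X_0(d)/(MB)+\Ra^\gamma X_1(e)$. By \eqref{parameters}, the linear part of \eqref{de} has norm
\[
\lesssim MB+\Ra^{-\gamma}+\Ra^\gamma M^2B^2/\delta=o(1).
\]
Since $X_0(V^\sharp)+X_1(b)\lesssim U$ and $\Ra^\gamma MB\le1$, the inhomogeneous part has norm $\lesssim U$. So \eqref{de} has a solution with
\begin{equation}\label{de_bound}
X_0(d)\lesssim MBU,\qquad X_1(e)\lesssim\Ra^{-\gamma}U.
\end{equation}
The field $V^\sharp+b+d+e$ lies in $\cV^\beta$. As $(\Sigma V)_y=0$, the field $\tilde u=V+b+d+e$ satisfies $(\Sigma\tilde u)_s+\beta(\Sigma\tilde u)_y=0$. Green's formula then gives $\fa(\tilde u,v)=\Ra\int\vartheta v_3$ for $v\in\cV^\beta$. The form $\fa$ is definite on $\cV^\beta$ by Lemma \ref{lem_korn}, so the claim follows from \eqref{modified}.

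\emph{Argument for (a) and (b).} Since $\bar d^\flat=0$, we have $A=V^\sharp+\bar e^\flat$. So (a) and $\|u\|_\infty\lesssim U$ follow from \eqref{sharp} and \eqref{de_bound}. Put $b_1=d'+e'$. By periodicity $|e'|\lesssim PU$, whence $|b_1|\lesssim MBU$. The data of $b_1$ are supported in the strips, and their norms are bounded by a power of $\Ra$. Lemma \ref{lem_weight}, with $\phi$ the distance to the strips, gives the decay.

\emph{Argument for (c).} By (a) and H\"older continuity, $|A-U_0\tau|\lesssim\ell^{\gamma/2}U=M^{-21}U$. We have $u-A=b+d+(e-\bar e^\flat)$. Since $e_y=0$ on the wall, $|b|+|e-\bar e^\flat|\lesssim PU\le M^{-21}BU$ in the region considered. Together with \eqref{de_bound} this gives the bound for $u_s-U_0$, which by symmetry also holds over the upper strip. Moreover
\[
\delta\|\nabla u\|_\infty+\delta^2\|\nabla^2u\|_q\lesssim\delta\Ra+MBU\lesssim M^{-21}U.
\]
As $d=U_0\cG\beta+\cG(\beta(u_s-U_0))$, estimate \eqref{G_bound} shows $\|d-U_0\cG\beta\|_\infty\lesssim M^{-20}BU$.

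It remains to compare $\cG\beta$ with $W$, which we extend to the upper strip by symmetry. The field $W$ is divergence-free and satisfies the same boundary conditions as $\cG\beta$. On a pulse of scale $\lambda$ use the pressure
\[
p=\mp2a(s)\lambda^{-1}e^{-r/\lambda}\cos(y/\lambda-2\pi i/m)\,\varsigma(r/\lambda-\Lambda).
\]
The residual $f=-\Delta W+\nabla p$ consists of $-\partial_s^2W+\tau\,\partial_sp$ and of negligible terms from the cutoff. Hence $|f|\lesssim B^2/\lambda^2$. For fixed $s$ it has the single wave number $1/\lambda$ in $y$, so $f=\partial_y^2\tilde f$ with $|\tilde f|\lesssim B^2$. By \eqref{w2q},
\[
\|\cS f\|_q+\delta^2\|\nabla^2\cS f\|_q\lesssim\|\tilde f\|_q+\delta^2\|f\|_q\lesssim B^2.
\]
Since $W-\cG\beta=\cS f$, estimate \eqref{sobolev} gives $\|W-\cG\beta\|_\infty\lesssim MB^2\le M^{-21}B$.
\end{proof}

Let $\psi$ be the stream function of $A$, with $\psi=0$ on $\partial D$ and $\partial_r\psi=A_s$. By Lemma \ref{lem_velocity}(a) and H\"older continuity, $U/4\le A_s\lesssim U$ in a collar of fixed width. Thus $s$ and
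\[
z=\psi/U_0
\]
are uniformly bi-Lipschitz coordinates on an annulus $\{0<z<z_1\}$, with $z_1>0$ independent of $\Ra$. We set $z=z_1$ on the rest of $D$. Then $A\cdot\nabla z=0$ and $z\circ\iota=z$.

If $f\in H^1(D)$ is odd and vanishes outside the annulus, define
\begin{equation}\label{primitive}
g(s,z)=-\frac12\int_s^{s+S}\frac{f}{A\cdot\nabla s}(\tilde s,z)\,d\tilde s,
\end{equation}
extended by zero. Then $A\cdot\nabla g=f$, and $g$ vanishes on every streamline on which $f$ does. Since functions in $W^{1,q_0}(D)$ are multipliers on $H^1(D)$, we have $\|g\|_{H^1}\lesssim U^{-1}\|f\|_{H^1}$. If $f=0$ on $\Gamma^\pm$, then $g$ is constant on each plate, and \eqref{flux} becomes
\begin{equation}\label{mean_heat}
\int_D\bar\vartheta f=\Nu\,(g^+-g^-)+\int_D(\nabla\bar\theta-J)\cdot\nabla g,\qquad J=\overline{u'\theta'}.
\end{equation}

The next lemma is a quantitative form of homogenization inside closed streamlines (Batchelor 1956). It relies on $\Ra P^4\ll1$.

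\begin{lemma}[Isothermal Core]\label{lem_core}
One has $\|\bar\vartheta\|_{L^2(\{z\ge3z_1/4\})}\lesssim\Ra^{-5}$.
\end{lemma}

\begin{proof}
Let $E(t)=\int_{\{z>t\}}|\nabla\theta|^2$ and $\eta=z_1/(8\lceil3/\gamma\rceil)$, and suppose $z_1/4\le t\le z_1/2$. Poincar\'e's inequality in $y$, and in $s$ for the odd function $\bar\vartheta$, gives
\begin{equation}\label{poincare}
\int_{\{z>t\}}|\theta'|^2\lesssim P^2E(t),\qquad\int_{\{t<z<z_1\}}\bar\vartheta^2\lesssim E(t).
\end{equation}
Let $G=\{t+\eta<z<t+2\eta\}$. Apply \eqref{mean_heat} to $f=\zeta(z)\bar\vartheta$, where $\zeta\ge0$ is supported in $(t,z_1)$ and equals $1$ on $G$. Then $g^\pm=0$, and $|J|\lesssim\Ra P^2\,\overline{|\theta'|}$ on $\{z>t\}$. Therefore
\[
\int_G\bar\vartheta^2\lesssim U^{-1}(1+\Ra P^3)E(t)\lesssim P^2E(t).
\]
Next test \eqref{heat} with $\zeta(z)^2\vartheta$, where $\zeta$ now increases from $0$ to $1$ across $G$. Since $\bar u\cdot\nabla z=0$, one has $\int\vartheta^2u\cdot\nabla\zeta^2=\int(\vartheta^2-\bar\vartheta^2)u'\cdot\nabla\zeta^2$. By Lemma \ref{lem_velocity}(b) and \eqref{poincare},
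\[
E(t+2\eta)\lesssim\int_{G\times\T}\big(\vartheta^2+|\theta'||u'|\big)\lesssim(P^2+\Ra P^4)E(t)+\Ra^{-10}\lesssim\Ra^{-4\gamma}E(t)+\Ra^{-10}.
\]
By Lemma \ref{lem_nusselt}, $E\le\Nu\lesssim\Ra$. After $\lceil3/\gamma\rceil$ steps we obtain $E(z_1/2)\lesssim\Ra^{-10}$. The claim follows from \eqref{poincare} and Poincar\'e's inequality in $H^1_0(D)$, applied to $\bar\vartheta$ times a cutoff in $z$.
\end{proof}

The mean buoyancy force therefore acts like a wall stress, whose sign is fixed by the heat flux.

\begin{lemma}[Mean Force]\label{lem_force}
Let $k_*=\Ra\,\Nu\,|\tau_3|/(2A_s)$ on $\partial D$ and $N=\Nu+PU$. Then
\[
\|V-\cK k_*\|\lesssim\Ra^{-\gamma}\,\frac{\Ra N}{U}.
\]
\end{lemma}

\begin{proof}
The planar field $v=V-\cK k_*$ is symmetric, so $v_3$ is odd. On the wall $v_3=v_s\tau_3$, which vanishes on the plates. Apply \eqref{mean_heat} to $f=\zeta(z)v_3$, where $\zeta=1$ for $z\le3z_1/4$ and $\zeta(z_1)=0$. By convexity $\tau_3\ge0$ for $0\le s\le S$, so
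\[
\Ra\,\Nu\,(g^+-g^-)=\Ra\,\Nu\int_0^S\frac{v_s\tau_3}{A_s}\,ds=\int_{\partial D}k_*v_s.
\]
By Lemma \ref{lem_velocity}(b), $\|\theta'\|_2\lesssim P\,\Nu^{1/2}$ and $N\ge\Ra P^2$,
\[
\|\nabla\bar\theta\|_2+\|J\|_2\lesssim\Ra P^3\Nu^{1/2}+MBU(\Lambda P)^{1/2}\lesssim\Ra^{-2\gamma}N.
\]
Here we wrote the first term as $(\Ra P^4)^{1/2}(\Ra P^2\Nu)^{1/2}$. Together with Lemma \ref{lem_core} this yields
\[
\fa(v,v)=\Ra\int_D\bar\vartheta v_3-\int_{\partial D}k_*v_s\lesssim\Ra^{-2\gamma}\frac{\Ra N}{U}\|v\|_{H^1}.
\]
So $\|v\|_{H^1}\lesssim\Ra^{-2\gamma}\Ra N/U$ by Lemma \ref{lem_korn}. On the other hand, \eqref{w2q} and Lemma \ref{lem_rough} give $\|v\|_{W^{1,4}}\lesssim\Ra+\Ra N/U\lesssim\Ra^{1/2}\,\Ra N/U$. The claim follows from $\|v\|\lesssim\|v\|_{H^1}^{1-\gamma}\|v\|_{W^{1,4}}^\gamma$.
\end{proof}

The following lemma is the crucial one. It shows that the whole layer $\{z\le HP\}$ takes part in the exchange of heat.

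\begin{lemma}[Heat Exchange]\label{lem_exchange}
If $U\le\Lambda U_*$, then $\Nu\ge HPU/20$.
\end{lemma}

\begin{proof}
We may assume $\Nu\le\Lambda PU$. We use \eqref{renormalized} for $F(\theta)=3\theta^2-2\theta^3$ and for $1-F$. Note that $|F''|\le6$ and $0\le1-F(\theta)=F(1-\theta)\le3(1-\theta)^2$.

\emph{Step 1: Transported functions are almost constant along $u$.} Regard a transported function $\xi(s,y,z)$ as a function on $\Omega$ through $z=\psi/U_0$. By Lemma \ref{lem_velocity}(c), on its support $u_s>0$, $|\nabla z-\nabla r|\lesssim M^{-21}$ and $|z-r|\lesssim M^{-21}r$. Since $|z\partial_zw|\lesssim1$, we have $|W(s,y,r)-W(s,y,z)|\lesssim M^{-21}B$. As $u\cdot\nabla z=(u-A)\cdot\nabla z$, it follows that
\[
(u_y,\,u\cdot\nabla z)=u_sW(s,y,z)+O(M^{-20}BU).
\]
By the chain rule,
\begin{equation}\label{almost}
|u\cdot\nabla\xi|\lesssim M^{-20}BU\,|\nabla_{y,z}\xi|.
\end{equation}

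\emph{Step 2: Somewhere on the lower strip the layer is hot.} For a block $I$ of level $l$ define the flux of cold fluid entering it and an error term by
\begin{align*}
\Delta(I)&=\frac1{|I^\circ|}\int_{\{s\in I^\circ,\ z\le H\lambda_l\}}(1-F(\theta))\,u_s,\\
\cE(I)&=\int_{\{s\in I,\ z\le\Lambda P\}}\Big(|\nabla\theta|^2+\frac{|\nabla\theta|+M^{-20}BU}{z+\delta}\Big).
\end{align*}
For $l=0$, the condition $\theta=1$ on the plate and Poincar\'e's inequality in $r$ give
\[
\Delta(I)\lesssim\frac{BU}{\delta}H^2\delta^2\cE(I)\le\Lambda^3\cE(I).
\]
For $l\ge1$ take $\xi_i$ from Lemma \ref{lem_transported}(a). Let $\zeta_i(s)$ rise linearly from $0$ to $1$ on $I^\circ$, and fall linearly back to $0$ on $I_i^\circ$. By \eqref{parameters}, $|\partial_s\zeta_i|\le B/\delta\le(z+\delta)^{-1}$ for $z\le\Lambda P$. So \eqref{renormalized} with the test function $\zeta_i\xi_i$, together with \eqref{almost}, gives
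\[
\frac1{|I^\circ|}\int_{\{s\in I^\circ\}}(1-F(\theta))u_s\xi_i\le\Delta(I_i)+CM^3\Lambda^{K+2}\cE(I).
\]
The integrand is nonnegative. Summing over $i$ and using the covering property, we find
\[
\Delta(I)\le\sum_{i=1}^m\Delta(I_i)+M^5\cE(I).
\]
Blocks of the same level do not overlap, and $K$ is bounded. By iteration, the sum of $\Delta(I)$ over the $M^{14}$ blocks of level $K$ is $\lesssim M^5\cE([0,\ell])$. Since $B\ell=M^{16}P$ and $\ell/\delta\le MBU\ell=M^{17}PU$,
\[
\cE([0,\ell])\lesssim\Nu+(\Nu\,\ell/\delta)^{1/2}+M^{-20}BU\ell\Lambda\lesssim M^{17/2}\Lambda^{1/2}PU.
\]
Hence some block $I$ of level $K$ satisfies $\Delta(I)\le PU$.

\emph{Step 3: The layer carries its heat to the upper plate.} Define $\chi$ over the lower strip by Lemma \ref{lem_transported}(b), over the upper strip by $\chi\circ\iota=\chi$, and elsewhere as $\chi_0(z)$. Over the strips we use \eqref{almost}. Elsewhere $u\cdot\nabla\chi=u'\cdot\nabla\chi$, and $\nabla\chi=O(1/P)$ is supported in a layer of thickness $O(P)$. By Lemma \ref{lem_velocity}(b),
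\[
\int_\Omega|u\cdot\nabla\chi|\lesssim M^{-19}\Lambda^2BU\ell+\Ra P^2+MBU\Lambda P\lesssim PU.
\]
Let $\zeta(s)$ rise linearly from $0$ to $1$ on $I^\circ$, and fall linearly back to $0$ on $I^\circ+S$. Then $\|\nabla(\zeta\chi)\|_2^2\lesssim M^3/P$. As $P^2U\ge\Ra P^3$, this gives $\|\nabla\theta\|_2\|\nabla(\zeta\chi)\|_2\lesssim(\Lambda M^3U)^{1/2}\le PU$. Thus \eqref{renormalized} with the test function $\zeta\chi$ yields
\[
\frac1{|I^\circ|}\int_{\{s\in I^\circ\}}F(\theta)u_s\chi_0-\frac1{|I^\circ|}\int_{\{s\in I^\circ+S\}}F(\theta)u_s\chi_0\le6\Nu+CPU.
\]
For fixed $s$, the flux of $u$ through $\{z\le t\}$ is $U_0t$. So the first term is at least $HPU_0-\Delta(I)$. By symmetry, the second term is obtained from the first by replacing $F$ with $1-F$, so it is at most $\Delta(I)+2PU_0$. As $U_0\ge U/2$, we conclude that $6\Nu\ge(H/2-C)PU$. The claim follows because $H\to\infty$.
\end{proof}

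\begin{proof}[Proof of Proposition \ref{prop_apriori}]
By Lemma \ref{lem_velocity}(a),
\begin{equation}\label{k_bounds}
\|k_*\|_\infty\le\frac{\Ra\,\Nu}{U}\le C_0C_1\|k_*\|_1.
\end{equation}
Suppose that $\Nu<PU$. Then Lemmas \ref{lem_rough} and \ref{lem_force} give $\|V\|\lesssim\Ra P=U_*$, so $U\lesssim U_*$ by \eqref{control}. This contradicts Lemma \ref{lem_exchange}. Hence
\[
\Nu\ge PU\ge\Ra P^2.
\]
Lemma \ref{lem_force} and \eqref{k_bounds} now show $\|V-\cK k_*\|\lesssim\Ra^{-\gamma}\|k_*\|_1$. By \eqref{k_bounds} we also have $\|k_*\|_4\le C_0C_1^{3/4}\|k_*\|_1$. For large $\Ra$, Lemmas \ref{lem_positive} and \ref{lem_rough} therefore give
\[
V_{\min}\ge\frac{c_0}{2}\|k_*\|_1,\qquad\|V\|\le C_0C_1^{3/4}\|k_*\|_1.
\]
Fix $C_1$ so large that $C_0C_1^{3/4}<c_0C_1/2$. Then $V_{\min}>\|V\|/C_1$.

Finally, suppose that $V_{\min}\le U_*$. Then $U=U_*$, and Lemma \ref{lem_exchange} gives $V_{\min}\gtrsim\Ra\,\Nu/U\gtrsim HU_*$. This is impossible for large $\Ra$.
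\end{proof}

\subsection{Proof of the Theorems}\label{sec_proofs}

\begin{proof}[Proof of Theorem \ref{thm_upper}]
Testing \eqref{momentum} with $u$ and using Lemma \ref{lem_nusselt} gives $\|\D u\|_2^2\lesssim\Ra(1+\Nu)$. Let $\zeta(s)$ be smooth, equal to $1$ on $\Gamma^-$ and to $0$ on $\Gamma^+$. For small $\eta>0$ use \eqref{flux} with
\[
g=\zeta(s)\big(1-(r+h)/\eta\big)_+.
\]
The function $u\cdot\nabla(r+h)$ vanishes on the wall, and its derivative in $r$ is $O(|\nabla u|+|u^\flat|)$. By the fundamental theorem of calculus, H\"older's inequality and Lemma \ref{lem_korn}, we have $\|u\cdot\nabla g\|_1\lesssim\eta^{1/2}\|\D u\|_2$. Therefore
\[
\Nu\lesssim\eta^{-1/2}\Nu^{1/2}+\eta^{1/2}\Ra^{1/2}(1+\Nu)^{1/2}.
\]
The choice of $\eta$ as a small multiple of $\Ra^{-1/2}$ proves the claim. None of these constants depends on $\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_main}]
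Fix $\Ra$ as in Proposition \ref{prop_apriori}. Take $\beta$ and $Y$ from Section \ref{sec_pattern}, and $h_j$ from \eqref{grooves} with $j$ a large multiple of $1/P$. Then $\Omega_{h_j}$ is invariant under $\iota$ and under $y\mapsto y+2\pi P$. By Lemma \ref{lem_grooves}(a), the forms $\fa_{h_j}$ are uniformly coercive on $\cV_{h_j}$.

Given a symmetric $u\in\cV_{h_j}$, let $\theta$ solve \eqref{heat}, and let $\tilde u\in\cV_{h_j}$ solve
\begin{equation}\label{fixed_point}
\fa_{h_j}(\tilde u,v)+\Pr^{-1}\int_{\Omega_{h_j}}(u\cdot\nabla\tilde u)\cdot v=\Ra\int_{\Omega_{h_j}}\vartheta v_3+\sigma(\theta|_\Omega)\,\fa(R,v|_\Omega)
\end{equation}
for all $v\in\cV_{h_j}$. Both problems are uniquely solvable by the Lax-Milgram theorem, so $(\tilde u,\theta)$ is symmetric. Since $|\vartheta|\le\frac12$ and $\sigma\lesssim\Ra$, the field $\tilde u$ lies in a ball of $\cV_{h_j}$ whose radius is independent of $u$, $j$ and $\Pr$. The symmetric fields in this ball form a convex set that is compact in $L^4$. By uniqueness, $u\mapsto\tilde u$ is continuous on it. Schauder's theorem gives a fixed point.

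We claim that, for $j$ and $\Pr$ large enough, every fixed point satisfies $\sigma=0$ and $\Nu\ge\frac12\Ra P^2$. Otherwise there are fixed points $(u_j,\theta_j)$ that violate this, along a sequence on which both $j$ and $\Pr$ tend to infinity. The $u_j$ are bounded in $H^1$, and so are the $\theta_j$ by Lemma \ref{lem_nusselt}. Along a subsequence their restrictions to $\Omega$ converge weakly to a symmetric pair $(u,\theta)$, and $u\in\cV^\beta$ by Lemma \ref{lem_grooves}(a). Pulling back by the diffeomorphisms $\Omega\to\Omega_{h_j}$, which tend to the identity in $C^1$, shows that $\theta$ solves \eqref{heat} in $\Omega$.

The temperatures converge in every $L^q(\Omega)$ with $q<\infty$. So by \eqref{w2q} all quantities in \eqref{control} converge. Testing \eqref{fixed_point} with the fields $v_j$ of Lemma \ref{lem_grooves}(b) yields \eqref{modified} in the limit, because the inertial term is $O(\Pr^{-1})$.

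Thus Proposition \ref{prop_apriori} applies to $(u,\theta)$. Its first inequality is strict, so it also holds for $\theta_j|_\Omega$ when $j$ is large. This means $\sigma(\theta_j|_\Omega)=0$. By lower semicontinuity, $\liminf_j\int|\nabla\theta_j|^2\ge\Ra P^2$. This contradiction proves the claim.

A fixed point with $\sigma=0$ solves \eqref{momentum} and \eqref{heat}. It satisfies
\[
\Nu\ge\tfrac12\Ra P^2\ge\tfrac18\Ra^{\frac12-2\gamma}\ge\Ra^{\frac12-\varepsilon}.
\]
Discarding finitely many $j$ and relabeling concludes the proof.
\end{proof}

\section*{References}

{\small\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

Agmon, S., A. Douglis and L. Nirenberg (1964). Estimates near the boundary for solutions of elliptic partial differential equations satisfying general boundary conditions II. \emph{Comm. Pure Appl. Math.} 17.

Batchelor, G. K. (1956). On steady laminar flow with closed streamlines at large Reynolds number. \emph{J. Fluid Mech.} 1.

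Bleitner, F. (2024). \emph{Buoyancy-Driven Flows With Navier-Slip Boundary Conditions}. Dissertation, University of Hamburg. arXiv:2409.14230.

Bleitner, F. and C. Nobili (2024). Scaling laws for Rayleigh-B\'enard convection between Navier-slip boundaries. \emph{J. Fluid Mech.} 998.

Bucur, D., E. Feireisl and \v{S}. Ne\v{c}asov\'a (2008). On the asymptotic limit of flows past a ribbed boundary. \emph{J. Math. Fluid Mech.} 10.

Busse, F. H. (1969). On Howard's upper bound for heat transport by turbulent convection. \emph{J. Fluid Mech.} 37.

Casado-D\'iaz, J., M. Luna-Laynez and F. J. Su\'arez-Grau (2010). Asymptotic behavior of a viscous fluid with slip boundary conditions on a slightly rough wall. \emph{Math. Models Methods Appl. Sci.} 20.

Chini, G. P. and S. M. Cox (2009). Large Rayleigh number thermal convection: heat flux predictions and strongly nonlinear solutions. \emph{Phys. Fluids} 21.

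Choffrut, A., C. Nobili and F. Otto (2016). Upper bounds on Nusselt number at finite Prandtl number. \emph{J. Differential Equations} 260.

Ding, Z., X. Jin, H. Li and B. Wen (2026). Rigorous $\Ra^{2/5}$ bound on heat transport in stress-free Rayleigh-B\'enard convection. arXiv:2612.03184.

Doering, C. R. and P. Constantin (1996). Variational bounds on energy dissipation in incompressible flows. III. Convection. \emph{Phys. Rev. E} 53.

Doering, C. R. and I. Tobasco (2019). On the optimal design of wall-to-wall heat transport. \emph{Comm. Pure Appl. Math.} 72.

Drivas, T. D., H. Q. Nguyen and C. Nobili (2022). Bounds on heat flux for Rayleigh-B\'enard convection between Navier-slip fixed-temperature boundaries. \emph{Phil. Trans. R. Soc. A} 380.

Gazzola, F. and G. Sweers (2008). On positivity for the biharmonic operator under Steklov boundary conditions. \emph{Arch. Ration. Mech. Anal.} 188.

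Goluskin, D. and C. R. Doering (2016). Bounds for convection between rough boundaries. \emph{J. Fluid Mech.} 804.

Howard, L. N. (1963). Heat transport by turbulent convection. \emph{J. Fluid Mech.} 17.

Jimenez, J. and J. A. Zufiria (1987). A boundary-layer analysis of Rayleigh-B\'enard convection at large Rayleigh number. \emph{J. Fluid Mech.} 178.

Kraichnan, R. H. (1962). Turbulent thermal convection at arbitrary Prandtl number. \emph{Phys. Fluids} 5.

Kumar, A. (2024). Three dimensional branching pipe flows for optimal scalar transport between walls. \emph{Nonlinearity} 37.

Malkus, W. V. R. (1954). The heat transport and spectrum of thermal turbulence. \emph{Proc. R. Soc. Lond. A} 225.

Roberts, G. O. (1979). Fast viscous B\'enard convection. \emph{Geophys. Astrophys. Fluid Dyn.} 12.

Roche, P.-E., B. Castaing, B. Chabaud and B. H\'ebral (2001). Observation of the $\frac12$ power law in Rayleigh-B\'enard convection. \emph{Phys. Rev. E} 63.

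Seis, C. (2015). Scaling bounds on dissipation in turbulent flows. \emph{J. Fluid Mech.} 777.

Spiegel, E. A. (1963). A generalization of the mixing-length theory of turbulent convection. \emph{Astrophys. J.} 138.

Stroock, A. D., S. K. W. Dertinger, A. Ajdari, I. Mezi\'c, H. A. Stone and G. M. Whitesides (2002). Chaotic mixer for microchannels. \emph{Science} 295.

Toppaladoddi, S., S. Succi and J. S. Wettlaufer (2017). Roughness as a route to the ultimate regime of thermal convection. \emph{Phys. Rev. Lett.} 118.

Whitehead, J. P. and C. R. Doering (2011). Ultimate state of two-dimensional Rayleigh-B\'enard convection between free-slip fixed-temperature boundaries. \emph{Phys. Rev. Lett.} 106.

Whitehead, J. P. and C. R. Doering (2012). Rigid bounds on heat transport by a fluid between slippery boundaries. \emph{J. Fluid Mech.} 707.

Zhu, X., R. J. A. M. Stevens, R. Verzicco and D. Lohse (2017). Roughness-facilitated local $1/2$ scaling does not imply the onset of the ultimate regime of thermal convection. \emph{Phys. Rev. Lett.} 119.

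}

\end{document}
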